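\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dimAR}{\dim_{\rm AR}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{example}[equation]{Example}

\title[Kleiner's conjecture on manifolds]{On Kleiner's Conjecture and the Attainment of Conformal Dimension on Manifolds}
\author{Claude}
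\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kleiner conjectured that a self-similar space with the combinatorial Loewner property is quasisymmetric to a Loewner space. This is true on the $2$-sphere, and the known counterexamples are far from being manifolds. We show that the conjecture fails on every closed triangulated manifold of dimension $n\geq 3$, and for every exponent $Q>n$. The counterexamples come from a new family of self-affine metrics, for which the relevant moduli can be computed by hand.

We also consider boundaries of hyperbolic groups. By a theorem of Bonk and Kleiner, Cannon's conjecture amounts to the statement that every boundary homeomorphic to $\bS^2$ attains its conformal dimension. We show that this statement is false for $\bS^n$ for all $n\geq 3$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
In this paper we disprove Kleiner's conjecture \cite[Conjecture 7.5]{KleinerICM} for self-similar spheres of all dimensions $n\geq3$. We also construct hyperbolic groups whose boundaries are such spheres and do not attain their conformal dimensions. Both results contrast with dimension two, where these questions originated. Section \ref{sec:concepts} collects the definitions and the results that we quote.

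\subsection{Main theorems}
The Loewner spaces of Heinonen and Koskela \cite{HK} support a full theory of quasiconformal maps, and it is therefore valuable to know when a space can be deformed quasisymmetrically into one of them. The model case is that of spheres. Bonk and Kleiner \cite{BK05} showed that if the boundary of a hyperbolic group is a $2$-sphere and attains its conformal dimension, then it is Loewner, and hence quasisymmetric to the round sphere. A discrete and more easily verified condition, the combinatorial Loewner property (CLP), was studied by Bourdon and Kleiner \cite{BourK}. Kleiner proposed that it suffices.

\begin{conjecture}\label{conj}
If an approximately self-similar space, or the boundary of a hyperbolic group, has the CLP, then it is quasisymmetric to a Loewner space.
\end{conjecture}

For spaces homeomorphic to $\bS^2$ the conjecture is true \cite[Section 3]{BourK}. In general it was disproved by Anttila and Eriksson-Bique \cite{AEB24}, whose examples are Menger curves. This left room for a uniformization theorem for manifolds. Our main result rules it out in each dimension above two.

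\begin{theorem}\label{thm:main}
Let $M$ be a closed connected triangulated manifold of dimension $n\geq3$, for instance $\bS^n$, and let $Q>n$. Then the topology of $M$ is induced by an Ahlfors regular and approximately self-similar metric $d$ with the combinatorial $Q$-Loewner property, such that $(M,d)$ is not quasisymmetric to a Loewner space. The conformal dimension of $(M,d)$ is $Q$, and it is not attained.
\end{theorem}

The conformal dimension of an $n$-manifold is at least $n$, so the theorem covers all possible exponents apart from the endpoint $Q=n$.

Our second result concerns groups. By \cite{BK05}, Cannon's conjecture is equivalent to the attainment of conformal dimension for all boundaries homeomorphic to $\bS^2$, and a proof of that conjecture was recently announced in \cite{Cannon}. In higher dimensions a boundary sphere need not be round, but it could still attain its conformal dimension, as the boundaries of all rank one symmetric spaces do. This also fails.

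\begin{theorem}\label{thm:groups}
For every $n\geq 3$ there is a closed locally ${\rm CAT}(-1)$ manifold of dimension $n+1$, with fundamental group $G$, such that $\partial G$ is homeomorphic to $\bS^n$ and does not attain its conformal dimension. The boundary $\partial G$ is not quasisymmetric to a Loewner space, and it does not have the CLP. Such groups lie in infinitely many quasi-isometry classes.
\end{theorem}

Since these boundaries lack the CLP, they are not counterexamples to Conjecture \ref{conj}. We do not decide whether a single sphere can be both a group boundary and a counterexample. Nor do our arguments decide the attainment problem for the Menger sponge.

\subsection{Background}
After \cite{AEB24}, attainment was studied for Laakso-type spaces in \cite{AEBR}, and counterexamples with other topologies were asked for in \cite{DEB}. Anttila and Eriksson-Bique \cite{AEB26} then showed that Cartesian powers of the Sierpi\'nski carpet, and of several other fractals, do not attain their conformal dimensions. The carpet itself was settled very recently \cite{CJQ,WWZ}. None of these spaces is a manifold, and \cite{AEB26} singles out manifolds as a class where examples are wanted. To our knowledge, neither a manifold counterexample to Conjecture \ref{conj} nor a non-attaining boundary sphere has been given before.

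The work closest to Theorem \ref{thm:main} is \cite{AEB26}. From it we take the idea of playing two mutually singular measures against each other at a density point. In that paper the measures are non-explicit energy measures on the factors of a product. Our metrics are not products, our measures are Bernoulli measures, and no theory of energy forms is needed.

The obstruction behind Theorem \ref{thm:groups} is that of Bourdon and Pajot \cite{BP}, who built non-attaining boundaries from amalgams: one part of the group carries a function of finite $p$-energy, and another part forces the conformal dimension above $p$. What is new here is the realization of this in closed manifolds. It combines congruence covers as in \cite{CD}, cone angles as in \cite{GT}, and the reflection construction of \cite{Davis}.

\subsection{New fractal metrics}
The local model for Theorem \ref{thm:main} is the cube $[0,1]^{n-1}\times[0,1]$. Its balls are boxes whose base is a triadic cube and whose height is a product of weights, one for each ternary digit of each coordinate of the base. This is reminiscent of the self-affine carpets of \cite{LG}, but here nothing is removed. In each coordinate direction the extremal curves are straight lines, so the modulus is given by series and parallel laws. In this respect the metrics are as computable as the iterated graph systems of \cite{AEB24}.

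The metrics are constructed in Section \ref{sec:metric}, the CLP is verified in Section \ref{sec:CLP}, and Theorem \ref{thm:main} is proved in Section \ref{sec:main}. Section \ref{sec:groups} proves Theorem \ref{thm:groups} and depends only on Section \ref{sec:concepts}.

\section{Core concepts}\label{sec:concepts}

\subsection{Conformal dimension}
Let $(X,d)$ be a compact metric space. It is \emph{Ahlfors $Q$-regular} if it carries a measure $\mu$ with $\mu(B(x,s))\asymp s^Q$ for $0<s\leq\diam X$. A metric $\theta$ on $X$ is \emph{quasisymmetric} to $d$ if there is a homeomorphism $\eta$ of $[0,\infty)$ with $\theta(x,y)/\theta(x,z)\leq\eta(d(x,y)/d(x,z))$ for all $x\ne z$ and $y$. The \emph{conformal dimension} $\dimAR(X)$ is the infimum of those $Q$ for which some such $\theta$ is $Q$-regular. It is \emph{attained} if the infimum is a minimum.

The space $X$ is \emph{approximately self-similar} if the rescaled balls $(B(x,s),d/s)$, $0<s\leq\diam X$, are uniformly biLipschitz homeomorphic to open subsets of $X$. Boundaries of hyperbolic groups with visual metrics have this property \cite[Section 3]{BourK}.

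We use the following form of Frink's lemma twice; see \cite[Proposition 14.5]{He}, whose proof does not require $\delta$ to separate points.

\begin{lemma}\label{lem:frink}
Let $\delta\geq0$ be symmetric, vanish on the diagonal, and satisfy $\delta(x,z)\leq K\max\{\delta(x,y),\delta(y,z)\}$. Then there are $\varepsilon\in(0,1]$ and a pseudometric $d$ with $d\asymp\delta^\varepsilon$.
\end{lemma}

\subsection{Combinatorial modulus}
Fix $L>1$. An \emph{approximation} of $X$ is a sequence of finite covers $G_k$, $k\geq0$, with the following property for some $\kappa\geq1$. Each $v\in G_k$ satisfies $B(z_v,\kappa^{-1}L^{-k})\subset v\subset B(z_v,\kappa L^{-k})$ for some $z_v$, and the inner balls are pairwise disjoint. A function $\rho:G_k\to[0,\infty)$ is \emph{admissible} for a family of curves $\Gamma$ if $\sum_{v\cap\gamma\neq\emptyset}\rho(v)\geq1$ for all $\gamma\in\Gamma$. We set
\[
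\Mod_Q(\Gamma,G_k):=\inf\Big\{\sum_{v\in G_k}\rho(v)^Q:\rho\text{ is admissible for }\Gamma\Big\}.
\]
The family of curves joining $E$ to $F$ is denoted by $\Gamma(E,F)$.

\subsection{Loewner and combinatorial Loewner properties}
A \emph{$Q$-Loewner space} is a $Q$-regular space in which the classical $Q$-modulus of $\Gamma(E,F)$, for disjoint non-degenerate continua $E,F$, has a positive lower bound depending only on an upper bound for $\Delta(E,F):=\dist(E,F)/\min\{\diam E,\diam F\}$. Its discrete counterpart is the following \cite{BourK,Clais}.

\begin{definition}
Let $Q>1$. A compact, arcwise connected, doubling space $X$ has the \emph{combinatorial $Q$-Loewner property} if there are positive increasing functions $\phi,\psi$ with $\psi(0+)=0$ such that the following hold.
\begin{enumerate}
\item[(CLP1)] If $E,F$ are disjoint continua with diameters at least $L^{-k}$, then $\Mod_Q(\Gamma(E,F),G_k)\geq\phi(\Delta(E,F)^{-1})$.
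\item[(CLP2)] If $s\geq L^{-k}$ and $\Lambda>1$, then
\[
\Mod_Q\big(\Gamma(\overline{B(x,s)},X\setminus B(x,\Lambda s)),G_k\big)\leq\psi(1/(\Lambda-1)).
\]
\end{enumerate}
\end{definition}

We quote four facts.
\begin{enumerate}
\item[(F1)] A compact $Q$-Loewner space has conformal dimension $Q$, which it therefore attains \cite{Tyson}. It has the combinatorial $Q$-Loewner property, and this property is a quasisymmetric invariant \cite[Theorem 2.6]{BourK}.
\item[(F2)] An approximately self-similar space with the combinatorial $Q$-Loewner property has conformal dimension $Q$; see \cite{Carrasco} and \cite[Lemma 4.2]{EB}.
\item[(F3)] If the boundary of a hyperbolic group attains its conformal dimension $Q>1$, then it is quasisymmetric to a $Q$-Loewner space \cite{BK05}.
\item[(F4)] Condition (CLP1) follows from its version for balls \cite[Proposition 2.9]{BourK}: for every $A>0$ there are $c,\Lambda>0$ such that, if $B_1,B_2$ are balls of radius $s\geq L^{-k}$ with $\dist(B_1,B_2)\leq As$, then the curves of diameter at most $\Lambda s$ joining them have $Q$-modulus at least $c$ on $G_k$.
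\end{enumerate}

\subsection{Proof of counterexamples}
Theorem \ref{thm:main} rests on two observations.
\begin{enumerate}
\item \textbf{Balance:} When $n\geq3$, non-constant weights can be chosen so that all $n$ coordinate directions are critical for the same exponent $Q$. This gives the CLP.
\item \textbf{Singularity:} Each critical direction comes with a measure, and a $Q$-regular measure must overlap it by a definite amount in every ball. Two of these measures are mutually singular, which is incompatible with the Lebesgue density theorem.
\end{enumerate}

\section{Self-affine metrics on manifolds}\label{sec:metric}

In Sections \ref{sec:metric}--\ref{sec:main} we fix $M$, $n\geq3$ and $Q>n$, and put
\[
m:=n-1,\qquad r:=\frac1{Q-1},\qquad Q':=\frac{Q}{Q-1}=1+r.
\]
Implicit constants may depend on these data, but never on levels or locations.

\subsection{The weights}
For $t\in(0,1/3]$ let
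\[
(u_0,u_1,u_2):=(t,1-2t,t),\qquad \lambda_i:=u_i^r,\qquad S:=\sum_i\lambda_i^{-1},\qquad T:=\sum_i\lambda_i^{r}.
\]

\begin{lemma}\label{lem:balance}
There is $t\in(0,1/3)$ for which $S^{n-2}=T^{Q-1}$.
\end{lemma}

\begin{proof}
At $t=1/3$ we have $S=3^{1+r}$ and $T=3^{1-r^2}$, so
\[
S^{n-2}=3^{(1+r)(n-2)}<3^{(1+r)(Q-2)}=T^{Q-1}.
\]
As $t\to0$, we have $S\to\infty$ while $T\leq3$. Since $n>2$, the intermediate value theorem applies.
\end{proof}

\begin{example}
For $n=3$ and $Q=4$ the equation reads
\[
2t^{-1/3}+(1-2t)^{-1/3}=\big(2t^{1/9}+(1-2t)^{1/9}\big)^3,
\]
and it has a solution between $0.008$ and $0.01$.
\end{example}

Fix $t$ as in Lemma \ref{lem:balance}. Besides $u$, we use the probability vectors
\[
\alpha_i:=\frac{1}{S\lambda_i},\qquad\beta_i:=\frac{\lambda_i^r}{T}.
\]
Note that $\alpha_1<1/3<u_1$.

A triadic interval $I\subset[0,1]$ of level $k$ has ternary digits $i_1,\dots,i_k$. For $w\in\{\lambda,u,\alpha,\beta\}$ put $w(I):=w_{i_1}\cdots w_{i_k}$. In this way $u,\alpha,\beta$ define non-atomic Bernoulli measures on $[0,1]$. Since $w_0=w_2$, adjacent intervals of the same level have weights whose ratio is $1$ or $(w_0/w_1)^{\pm1}$. In particular, these weights are comparable.

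For a triadic cube $C=I_1\times\dots\times I_m$ of level $k$, let $u(C):=\prod u(I_i)$, $\alpha(C):=\prod\alpha(I_i)$ and $\ell(C):=\prod\lambda(I_i)$. We call $\ell(C)$ the \emph{height} of $C$. Then
\begin{equation}\label{eq:id}
u(C)=\ell(C)^{Q-1},\qquad \ell(C)\prod_{i=2}^m\alpha(I_i)=\beta(I_1)^{Q-1},\qquad \ell(C)\alpha(C)=S^{-mk}.
\end{equation}
For the middle identity, both sides equal $\lambda(I_1)S^{-(n-2)k}$ by Lemma \ref{lem:balance}. Summing over all cubes of level $k$ gives
\begin{equation}\label{eq:sums}
\sum_C\frac{\ell(C)^Q}{\ell(C)}=\sum_Cu(C)=1,\qquad
\sum_C\frac{\beta(I_1)^Q}{\ell(C)}=\sum_C\beta(I_1)\prod_{i=2}^m\alpha(I_i)=1.
\end{equation}
The same holds with any other coordinate in place of the first. These two sums say that the vertical and the horizontal directions are critical for the exponent $Q$.

\subsection{Definition of the metric}
Let $K=[0,1]^n$, with points written as $(x,z)\in[0,1]^m\times[0,1]$. The barycentric subdivision of $M$ folds onto an $n$-simplex. Identify this simplex with $K$ by a homeomorphism that sends $n$ of its facets to the faces of $K$ through the origin, and the last facet to the union of the other $n$ faces. We obtain a map $\pi:M\to K$ that is a homeomorphism on each of the $N_0$ top-dimensional simplices. We call these simplices \emph{tiles}, and use $(x,z)$ as coordinates in each of them. Whether two given tiles meet over a point of $K$ depends only on which faces of $K$ contain that point.

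For $k\geq0$ let $\ell_k(x)$ be the largest height of a cube of level $k$ containing $x$. In each tile we measure vectors $(\xi,\zeta)$ at $(x,z)$, and volumes, by
\[
\max\Big\{3^k|\xi|_\infty,\ \frac{|\zeta|}{\ell_k(x)}\Big\}\qquad\text{and}\qquad d\vol_k:=\frac{3^{mk}}{\ell_k(x)}\,dx\,dz.
\]
Let $d_k$ be the resulting length metric on $M$, defined by piecewise linear paths. Write $ds_k$ for its length element and $B_k(p,R)$ for its open balls. Since $0<\lambda_i<1$, there are constants $1<a\leq a'$ with
\begin{equation}\label{eq:expand}
a\,d_k\leq d_{k+1}\leq a'd_k\qquad\text{and}\qquad\ell_k\leq a^{-k}.
\end{equation}

For $p\neq p'$ let $k(p,p')$ be the largest $k$ with $d_k(p,p')\leq1$, or $0$ if there is none. By \eqref{eq:expand}, the function $\delta(p,p'):=3^{-k(p,p')}$, extended by zero to the diagonal, satisfies the hypothesis of Lemma \ref{lem:frink}.

\begin{definition}
Let $d$ be a metric on $M$ with $d\asymp\delta^\varepsilon$, and let $L:=3^\varepsilon$.
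\end{definition}

By \eqref{eq:expand}, for every $R\geq1$ there is $R'\geq1$ such that for all $p$ and $k$,
\begin{equation}\label{eq:balls}
\begin{gathered}
B(p,L^{-k}/R')\subset B_k(p,1/R),\qquad B_k(p,R)\subset B(p,R'L^{-k}),\\
B_k(p,1/R')\subset B(p,L^{-k}/R),\qquad B(p,RL^{-k})\subset B_k(p,R').
\end{gathered}
\end{equation}
In particular, $d$ induces the topology of $M$.

\subsection{Basic properties}
An \emph{$A$-box of level $k$} is a set $C\times J$ in one tile, where $C$ is a cube of level $k$ and $J$ is an interval with $\ell(C)/A\leq|J|\leq\ell(C)$. A \emph{cell} is a $2$-box. An $A$-box of level $k$ has $d_k$-diameter at most $1$ and $\vol_k$-measure in $[1/A,1]$. A cell contains the $d_k$-ball of radius $1/4$ about its center in its interior.

A path of $d_k$-length $R$ changes $x$ by at most $R3^{-k}$, and adjacent cubes have comparable heights. Hence $\ell_k$ is constant on $B_k(p,R)$ up to a factor depending only on $R$, and this ball is covered by a number of cells of level $k$ bounded in terms of $R$. It follows that
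\begin{equation}\label{eq:vol}
\vol_k(B_k(p,R))\asymp_R1.
\end{equation}

Let $V_k$ be a maximal $1$-separated set for $d_k$. By \eqref{eq:balls}, the covers $G_k:=\{B_k(v,1):v\in V_k\}$ form an approximation of $(M,d)$, and we identify $G_k$ with $V_k$. By \eqref{eq:vol}, the balls $B_k(v,R)$, $v\in V_k$, have overlap bounded in terms of $R$.

Equip each tile with the product of $m$ copies of $\alpha$ and Lebesgue measure. By \eqref{eq:id}, every cell of level $k$ has measure comparable to $S^{-mk}$. Thus $(M,d)$ is Ahlfors regular, of dimension $m\log S/\log L$.

\subsection{Approximate self-similarity}

\begin{proposition}\label{prop:ss}
The space $(M,d)$ is approximately self-similar.
\end{proposition}

\begin{proof}
For balls whose radius is bounded from below, the identity map will do. So let $k$ be large, and let $p\in M$ have coordinates $(x,z)$. We define an affine map one coordinate at a time.

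Let $x_i^0$ be a point of $3^{-k}\Z$ nearest to $x_i$. Put $x_i^1:=x_i^0$ if $x_i^0\in\{0,1\}$, and $x_i^1:=1/3$ otherwise. Map the open $3^{-k}$-neighborhood of $x_i^0$ in $[0,1]$ onto the open $1/3$-neighborhood of $x_i^1$, by the increasing affine map of slope $3^{k-1}$. This sends triadic intervals of level $k+j$ to triadic intervals of level $1+j$ with the same last $j$ digits.

For the last coordinate let $h:=\ell_k(x)$, which is small. We use the map of slope $1/(2h)$ from $[0,h)$ onto $[0,1/2)$ if $z<h/2$, from $(1-h,1]$ onto $(1/2,1]$ if $z>1-h/2$, and from $(z-h/2,z+h/2)$ onto $(1/4,3/4)$ otherwise.

The product of these maps is a bijection between relatively open boxes of $K$, and it preserves the set of faces of $K$ containing each point. It therefore lifts, tile by tile, to a homeomorphism $F$ between open subsets of $M$. The domain of $F$ contains $B_k(p,c)$ and its image contains $B_1(F(p),c)$, with a uniform $c>0$.

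Throughout the domain, and for all $j\geq0$, we have $\ell_{k+j}\asymp h\,\ell_{1+j}\circ F$. Hence $F$ takes $d_{k+j}$-lengths to $d_{1+j}$-lengths up to a uniform factor. Let $p',p''\in B_k(p,c')$ with $c'$ small. A path from $p'$ of $d_{k+j}$-length less than $c/2$ stays in the domain, and likewise in the image. So $d_{k+j}(p',p'')\asymp d_{1+j}(F(p'),F(p''))$ as soon as either side is below a small constant. By \eqref{eq:expand}, the numbers $k(p',p'')-k$ and $k(F(p'),F(p''))$ differ by a bounded amount. That is,
\[
d(F(p'),F(p''))\asymp L^kd(p',p'').
\]
Finally, by \eqref{eq:balls}, every small ball $B(p,s)$ lies in $B_k(p,c')$ for some $k$ with $L^{-k}\asymp s$.
\end{proof}

\section{Combinatorial Loewner property}\label{sec:CLP}

The goal of this section is the following result.

\begin{theorem}\label{thm:CLP}
The space $(M,d)$ has the combinatorial $Q$-Loewner property.
\end{theorem}

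\subsection{A Poincar\'e inequality on boxes}
The optimal horizontal lines are distributed according to $\alpha$, and the optimal vertical lines according to $u$. These measures are mutually singular, so the two families cannot be concatenated directly. We pass from one distribution to the other one digit at a time, and the cost turns out to be summable.

Fix $k$. For a cube $D$ of level at most $k$ and $w\in\{u,\alpha\}$, let $w_D$ be the probability measure on $D$ that gives each subcube $C$ of level $k$ the mass $w(C)/w(D)$, spread uniformly over $C$. It is a product of $m$ measures on intervals.

Let $b=D\times J$ be an $A$-box of level $j\leq k$, and let $\omega_b$ be the product of $\alpha_D$ and normalized Lebesgue measure on $J$. To each of the $2n$ faces $\Phi$ of $b$ we attach a probability measure $\omega_\Phi$ on $\Phi$. If $x_i$ is constant on $\Phi$, then $\omega_\Phi$ is the product of the factors of $\omega_b$ other than the $i$-th. If $z$ is constant on $\Phi$, then $\omega_\Phi:=u_D$. Two boxes of level $j$ with a common face attach the same measure to it.

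\begin{lemma}\label{lem:PI}
Let $f$ be continuous on $b$, and let $g\geq0$ be a bounded Borel function such that $|f(p)-f(p')|\leq\int_{[p,p']}g\,ds_k$ for every segment $[p,p']\subset b$ parallel to a coordinate axis. Then, for every face $\Phi$ of $b$,
\[
\Big|\int f\,d\omega_b-\int f\,d\omega_\Phi\Big|\lesssim_A\|g\|,\qquad\text{where }\|g\|:=\Big(\int_bg^Q\,d\vol_k\Big)^{1/Q}.
\]
\end{lemma}

\begin{proof}
Dilate $x$ by $3^j$ and $z$ by $1/\ell(D)$. This replaces $k$ by $k-j$, and reduces the claim to the case $D=[0,1]^m$ and $1/A\leq|J|\leq1$. For a triadic cube $E$ put
\[
g_E(z):=\Big(\int_Eg(x,z)^Q\,\frac{3^{mk}}{\ell_k(x)}\,dx\Big)^{1/Q}.
\]
By H\"older's inequality, the mean of $g_D$ over $J$ is at most $A^{1/Q}\|g\|$.

\emph{Horizontal lines.} Fix $z$, and choose a segment across $D\times\{z\}$ in the $x_1$-direction at random, with $(x_2,\dots,x_m)$ distributed as under $\alpha_D$. Write $I_1\times\dots\times I_m$ for the cube of level $k$ containing $x$. By \eqref{eq:id}, H\"older's inequality and \eqref{eq:sums}, the expected value of $\int g\,ds_k$ over the segment is
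\begin{equation}\label{eq:hor}
\int_Dg\,3^{mk}\prod_{i=2}^m\alpha(I_i)\,dx=\int_Dg\,\beta(I_1)^{Q-1}\frac{3^{mk}}{\ell_k}\,dx\leq g_D(z).
\end{equation}
The same holds in the other horizontal directions. Averaging over $z$ proves the lemma for the faces on which some $x_i$ is constant.

Now rescale \eqref{eq:hor} to a cube $E$ of level at most $k$, and change one coordinate at a time. This gives
\begin{equation}\label{eq:slice}
\iint|f(x,z)-f(x',z)|\,d\alpha_E(x)\,d\alpha_E(x')\leq m\,\ell(E)^{1/Q}g_E(z).
\end{equation}

\emph{Changing the distribution.} For $0\leq i\leq k$ let $\sigma_i:=\sum_Eu(E)\alpha_E$, where the sum is over the cubes of level $i$. Then $\sigma_0=\alpha_D$ and $\sigma_k=u_D$. The measures $\sigma_i$ and $\sigma_{i+1}$ give the same mass $u(E)$ to each cube $E$ of level $i$. Conditioned on $E$, the first is $\alpha_E$, and the second has density at most $\max_l(u_l/\alpha_l)^m$ with respect to $\alpha_E$. So \eqref{eq:slice}, \eqref{eq:expand} and H\"older's inequality give
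\[
\Big|\int f(x,z)\,d(\sigma_{i+1}-\sigma_i)(x)\Big|\lesssim\sum_Eu(E)\ell(E)^{1/Q}g_E(z)\leq a^{-i/Q}g_D(z).
\]
Sum over $i$ and average over $z$. We find that $\int f\,d\omega_b$ differs by $\lesssim_A\|g\|$ from the mean of $f$ with respect to $u_D$ times normalized Lebesgue measure on $J$.

\emph{Vertical lines.} Let $z$ be constant on $\Phi$. The last mean differs from $\int f\,d\omega_\Phi$ by at most
\[
\int_D\int_J\frac{g}{\ell_k}\,dz\,du_D=\int_bg\,\ell_k^{Q-1}\,d\vol_k\leq\|g\|,
\]
where we again used \eqref{eq:id}, H\"older's inequality and \eqref{eq:sums}.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
The space $(M,d)$ satisfies {\rm(CLP1)}.
\end{proposition}

\begin{proof}
We check the condition in (F4). Let $B_i=B(p_i,s)$, $i=1,2$, with $L^{-k}\leq s\leq\diam M$ and $\dist(B_1,B_2)\leq As$. Constants in this proof may depend on $A$. By \eqref{eq:balls} we can choose $j\geq0$ with $L^{-j}\asymp s$ and $B_j(p_i,5)\subset B_i$. There is a path $\gamma$ from $p_1$ to $p_2$ of $d_j$-length at most a constant $R$.

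If $d_j(p_1,p_2)<5$, then $B_1\cap B_2$ contains arbitrarily short curves. If $k<j$, then $\gamma$ has $d_k$-length at most $R$. In either case some curve of the family meets only boundedly many sets of $G_k$, and the modulus is $\gtrsim1$. So assume that $k\geq j$ and $d_j(p_1,p_2)\geq5$.

The cubes of level $j$ met by the projection of $\gamma$ have comparable heights. Let $h$ be the least of these heights, and cut $[0,1]$ into equal intervals $J$ with $h/2\leq|J|\leq h$. The sets $C\times J$, with $C$ of level $j$, in all tiles, decompose $M$. Those that meet $\gamma$ are $A'$-boxes for a constant $A'$, and there are boundedly many of them. Their union $U$ satisfies $\diam U\lesssim s$.

Since $M$ is a manifold, a set of topological dimension $n-2$ does not separate it locally. Therefore any two boxes containing a given point of $\gamma$ are joined by a chain of boxes containing that point, in which consecutive boxes have a common face. We obtain such a chain $b_1,\dots,b_N$ in $U$ with $p_1\in b_1$, $p_2\in b_N$ and $N\lesssim1$. Here $b_1\subset B_1$, $b_N\subset B_2$, and the $d_k$-distance between $b_1$ and $b_N$ is at least $3$.

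Let $\rho$ be admissible for the curves in $U$ that join $B_1$ to $B_2$. Define
\[
g:=\sum_{v\in V_k}\rho(v)\mathbf 1_{B_k(v,2)},\qquad f(p):=\inf\int_{\gamma'}g\,ds_k,
\]
where the infimum is over piecewise linear paths $\gamma'$ in $U$ from $b_1$ to $p$. A path from $b_1$ to $b_N$ that meets $B_k(v,1)$ has length at least $1$ inside $B_k(v,2)$. Hence $f\geq1$ on $b_N$, while $f=0$ on $b_1$. The pair $f,g$ satisfies the hypotheses of Lemma \ref{lem:PI} on each $b_i$. Applying the lemma on both sides of each common face, and then \eqref{eq:vol} and bounded overlap, we get
\[
1\leq\int f\,d\omega_{b_N}-\int f\,d\omega_{b_1}\lesssim\Big(\int_Ug^Q\,d\vol_k\Big)^{1/Q}\lesssim\Big(\sum_v\rho(v)^Q\Big)^{1/Q}.\qedhere
\]
\end{proof}

\subsection{The upper bound}
Recall that $N_0\geq2$ is the number of tiles, and put $R_0:=2N_0+1$.

\begin{lemma}\label{lem:upper}
Let $R\geq1$, $j\leq k$ and $p\in M$. The curves in $B_j(p,R)$ of $d_j$-diameter at least $R_0$ have $Q$-modulus $\lesssim_R1$ on $G_k$.
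\end{lemma}

\begin{proof}
Let $C=I_1\times\dots\times I_m$ be a cube of level $j$ containing the $x$-coordinate of $p$. Let $H(y):=\beta([0,y])$, and consider the continuous functions on $M$ given by
\[
f_i:=\frac{H(x_i)}{\beta(I_i)}\quad(1\leq i\leq m),\qquad f_n:=\frac{z}{\ell(C)}.
\]
Let $h\asymp_R\ell(C)$ be the least height of a cube of level $j$ within distance $R3^{-j}$ of $C$.

Let $\gamma$ be a curve of the family. Suppose that along $\gamma$ each $x_i$ varies by less than $2\cdot3^{-j}$, and $z$ by less than $h$. Then $\gamma$ is covered by $N_0$ sets of $d_j$-diameter at most $2$, one in each tile, and so has diameter at most $2N_0$. This is impossible. Hence either some $x_i$ runs through a whole interval of level $j$ near $I_i$, or $z$ varies by at least $h$. In both cases $\sum_i\osc_\gamma f_i\gtrsim_R1$.

It follows that a bounded multiple of
\[
\rho(v):=\mathbf 1_{B_j(p,R+1)}(v)\sum_{i=1}^n\osc_{B_k(v,1)}f_i
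\]
is admissible. Write $I_1'\times\dots\times I_m'$ for the cube of level $k$ at a variable point. On $B_k(v,1)$, the function $H(x_i)$ varies by $\lesssim\beta(I_i')$ and $z$ varies by $\lesssim\ell_k$. So \eqref{eq:vol} gives
\[
\sum_v\rho(v)^Q\lesssim\int_{B_j(p,R+2)}\Big(\sum_{i=1}^m\frac{\beta(I_i')^Q}{\beta(I_i)^Q}+\frac{\ell_k^Q}{\ell(C)^Q}\Big)\,d\vol_k.
\]
The domain of integration is covered by boundedly many cells of level $j$, whose weights are comparable to those of $C$. By \eqref{eq:sums} and rescaling, each of them contributes $\lesssim_R1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CLP}]
By Proposition \ref{prop:lower}, only (CLP2) remains. Let $s\geq L^{-k}$ and $\Lambda>1$, and let $\Gamma$ be the family of curves from $\overline{B(p,s)}$ to $M\setminus B(p,\Lambda s)$. We may assume that $\Lambda s\leq\diam M$.

We first bound the modulus in terms of $\Lambda$. By \eqref{eq:balls} there is $j\geq0$ with $L^{-j}\asymp_\Lambda s$ such that each curve of $\Gamma$ has a subcurve of $d_j$-diameter at least $R_0$ inside $B_j(p,R)$, where $R=R(\Lambda)$. If $j\leq k$, apply Lemma \ref{lem:upper}. If $j>k$, then only $\lesssim_\Lambda1$ sets of $G_k$ meet $\overline{B(p,s)}$, and we let $\rho=1$ on these.

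Now let $\Lambda$ be large, and consider the shells $Y_j:=\{R_0\leq d_j(p,\cdot)\leq2R_0\}$. By \eqref{eq:expand} there is $j_0$ such that no set of $G_k$ meets two shells $Y_j$, $Y_{j'}$ with $j+j_0\leq j'\leq k$. By \eqref{eq:balls} there are $N\gtrsim\log\Lambda$ multiples $j$ of $j_0$ in $[0,k]$ for which every curve of $\Gamma$ crosses $Y_j$. For each of them, Lemma \ref{lem:upper} gives a function $\rho_j$ that is admissible for $\Gamma$, vanishes on the sets missing $Y_j$, and has $\sum\rho_j^Q\lesssim1$. The supports are disjoint, so the average of the $\rho_j$ shows that
\[
\Mod_Q(\Gamma,G_k)\lesssim N^{1-Q}\lesssim(\log\Lambda)^{1-Q}.
\]
The modulus is non-increasing in $\Lambda$, so these two bounds give a suitable $\psi$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Two singular measures}
We work in one tile, which we identify with $K$. Let
\[
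\nu_1:=u^{\otimes m}\otimes dz,\qquad\nu_2:=\beta\otimes\alpha^{\otimes(m-1)}\otimes dz.
\]
By \eqref{eq:id}, a cell $c=C\times J$ with $C=I_1\times\dots\times I_m$ satisfies
\begin{equation}\label{eq:nu}
\nu_1(c)\asymp\ell(C)^Q,\qquad\nu_2(c)\asymp\beta(I_1)^Q.
\end{equation}
Let $E_1\subset K$ be the set of points for which the digit $1$ has asymptotic frequency $u_1$ in the ternary expansion of $x_2$. Let $E_2:=K\setminus E_1$. Since $\alpha_1\neq u_1$, the law of large numbers shows that $\nu_i$ is concentrated on $E_i$ for $i=1,2$.

\begin{proposition}\label{prop:overlap}
Suppose that $\theta$ is quasisymmetric to $d$ and that $(M,\theta,\mu)$ is Ahlfors $Q$-regular. Then there is $c_0>0$ such that $\mu(E_i\cap c)\geq c_0\,\mu(c)$ for every cell $c$ and for $i=1,2$.
\end{proposition}

\begin{proof}
Constants may now depend on $\theta$ and $\mu$. The interior $c^\circ$ of a cell contains a $d$-ball of radius comparable to $\diam_dc$. A segment joining two opposite faces of $c$ also has $d$-diameter comparable to $\diam_dc$. By quasisymmetry \cite[Proposition 10.8]{He}, both statements hold for $\theta$ as well. In particular,
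\[
\mu(c^\circ)\asymp\mu(c)\asymp(\diam_\theta c)^Q.
\]

Let $c=C\times J$, and let $k$ be large. Divide $c$ into cells $c'=C'\times J'$ of level $k$, by cutting each column $C'\times J$ into equal parts. For any segment $\gamma$ joining opposite faces of $c$, the triangle inequality gives
\begin{equation}\label{eq:length}
\sum_{c'\cap\gamma\neq\emptyset}\mu(c'^\circ)^{1/Q}\gtrsim\diam_\theta\gamma\gtrsim\mu(c)^{1/Q}.
\end{equation}

We average this over two random segments. For $i=1$, take $\gamma=\{x\}\times J$, with $x$ distributed according to $u^{\otimes m}$ conditioned on $C$. It meets $c'$ with probability
\[
u(C')/u(C)=\big(\ell(C')/\ell(C)\big)^{Q-1}.
\]
For $i=2$, take $\gamma$ parallel to the $x_1$-axis, with $(x_2,\dots,x_m,z)$ distributed according to $\alpha^{\otimes(m-1)}\otimes dz$ conditioned on the corresponding face of $c$. By \eqref{eq:id}, it meets $c'$ with probability
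\[
\frac{|J'|}{|J|}\prod_{l=2}^m\frac{\alpha(I_l')}{\alpha(I_l)}\asymp\Big(\frac{\beta(I_1')}{\beta(I_1)}\Big)^{Q-1}.
\]
By \eqref{eq:nu}, in both cases the probability is comparable to $(\nu_i(c')/\nu_i(c))^{1/Q'}$. Hence \eqref{eq:length} yields $c_1>0$, independent of $c$ and $k$, with
\begin{equation}\label{eq:affinity}
\sum_{c'}\Big(\frac{\mu(c'^\circ)}{\mu(c)}\Big)^{1/Q}\Big(\frac{\nu_i(c')}{\nu_i(c)}\Big)^{1/Q'}\geq c_1.
\end{equation}

Choose a compact set $F\subset E_i\cap c$ with $\nu_i(c\setminus F)\leq(c_1/2)^{Q'}\nu_i(c)$. Faces of cells are $\nu_i$-null. So, by H\"older's inequality, the cells that miss $F$ contribute at most $c_1/2$ to \eqref{eq:affinity}. The others contribute at most $(\mu(F_k)/\mu(c))^{1/Q}$, where $F_k$ is their union. The sets $F_k$ lie in arbitrarily small neighborhoods of $F$ as $k\to\infty$. We conclude that $\mu(F)\geq(c_1/2)^Q\mu(c)$.
\end{proof}

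\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The space $(M,d)$ is Ahlfors regular and approximately self-similar by Section \ref{sec:metric}, and it has the combinatorial $Q$-Loewner property by Theorem \ref{thm:CLP}. By (F2), its conformal dimension is $Q$.

Suppose that this value is attained by $(\theta,\mu)$. Proposition \ref{prop:overlap} gives $\mu(E_1)>0$. Since $\mu$ is doubling, $E_1$ has a density point $p$. Choose cells $c_k\ni p$ of level $k$. Each lies in a $\theta$-ball about $p$ of comparable measure, so $\mu(E_2\cap c_k)/\mu(c_k)\to0$. This contradicts Proposition \ref{prop:overlap}. Hence the conformal dimension is not attained, and by (F1) the space is not quasisymmetric to a Loewner space of any exponent.
\end{proof}

\section{Boundaries of hyperbolic groups}\label{sec:groups}

Fix $n\geq3$. We construct closed manifolds $N_q$, $q\geq2$, which all contain the same hyperbolic manifold $A$ with totally geodesic boundary. The piece $A$ produces a curve family with vanishing $p$-modulus, for all $p$ above a threshold that does not depend on $q$. Elsewhere, $N_q$ contains a building whose conformal dimension grows with $q$.

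\subsection{A hyperbolic manifold with corners}\label{subsec:corners}
Let $\varphi=(1+\sqrt5)/2$ and $\mathcal O=\Z[\varphi]$. The outer unit normals $p_1,\dots,p_5\in\R^{2,1}$ of the regular right-angled pentagon satisfy $\langle p_i,p_{i+1}\rangle=0$ and $\langle p_i,p_{i+2}\rangle=-\varphi$. The Galois conjugate of their Gram matrix has the eigenvalues $1+2\varphi^{-1}\cos(4\pi j/5)\geq0$. Add orthonormal vectors $e_1,\dots,e_{n-1}$, orthogonal to $\R^{2,1}$. The $\mathcal O$-module $\mathcal L\subset\R^{n+1,1}$ spanned by the $p_i$ and $e_j$ has rank $n+2$, and the conjugate form on it is positive definite. So the automorphisms of $\mathcal L$ preserving $\bH^{n+1}$ form a cocompact arithmetic lattice $\Delta$, and the hyperplanes $w^\perp$ of the unit vectors $w\in\mathcal L$ form a locally finite family.

Doubling the pentagon along a side gives a right-angled hexagon $\Pi$. Its outer unit normals $v_1,\dots,v_6$, in cyclic order, lie in $\mathcal L$. The ideal boundary of the polyhedron
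\[
D:=\{y\in\bH^{n+1}:\langle y,v_i\rangle\leq0\text{ and }\langle y,e_j\rangle\leq0\text{ for all }i,j\}
\]
has interior. Move $p_1$ by a high power of a loxodromic element of $\Delta$ whose attracting point lies in this interior and whose repelling point is not on the ideal boundary of $p_1^\perp$. We get a unit vector $w_0\in\mathcal L$ such that the half-space $\langle y,w_0\rangle\geq0$ lies in the interior of $D$, and $\langle w_0,w\rangle<-1$ for each of the vectors $w=v_i,e_j$. Let
\[
\mathcal V:=\{v_1,\dots,v_6,e_1,\dots,e_{n-1},w_0\}.
\]
Two distinct vectors of $\mathcal V$ have inner product equal to $0$ or less than $-1$.

Let $\Delta_N$ be the principal congruence subgroup of level $N\in\Z$, $N\geq3$, which is torsion-free. We say that the hyperplane $(\gamma w)^\perp$, with $\gamma\in\Delta_N$ and $w\in\mathcal V$, has \emph{color} $w$. Let $\Omega$ be a closed ball containing $\Pi$ and a point of $w_0^\perp$ in its interior.

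\begin{lemma}\label{lem:colors}
For $N$ large, colors are well defined and the following hold.
\begin{enumerate}
\item Distinct hyperplanes of the same color are at distance at least $\operatorname{arccosh}2$, and no element of $\Delta_N$ exchanges the two sides of a colored hyperplane.
\item Hyperplanes of distinct colors $w,w'$ meet only if $\langle w,w'\rangle=0$, and then they meet orthogonally.
\item The only colored hyperplanes meeting $\Omega$ are among the $w^\perp$, $w\in\mathcal V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w,w'\in\mathcal V$ and $\gamma\in\Delta_N$, the number $\langle\gamma w,w'\rangle-\langle w,w'\rangle$ lies in $N\mathcal O$. Its conjugate has absolute value at most $2$. So the number is either zero or at least $N^2/2$ in absolute value. For large $N$, this means that $\langle\gamma w,w'\rangle=\langle w,w'\rangle$ or $|\langle\gamma w,w'\rangle|>2$. Moreover, $\langle\gamma w,w\rangle=1$ forces $\gamma w=w$, since the conjugate form is definite. This gives (1), (2), and that colors are well defined. Only finitely many unit vectors of $\mathcal L$ have hyperplanes meeting $\Omega$, and for large $N$ they are pairwise incongruent modulo $N$. This gives (3).
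\end{proof}

Fix such an $N$. Let $\widetilde P$ be the closure of the complementary component of the colored hyperplanes that agrees with $D\cap\{\langle y,w_0\rangle\leq0\}$ in $\Omega$. It is a right-angled convex polyhedron. The hexagon $\Pi$ is one of its faces, and the whole of $w_0^\perp$ is one of its facets. Let $\widetilde A\supset\widetilde P$ be the closure of a complementary component of the hyperplanes of color $w_0$ alone.

Let $P$ and $A$ be the quotients of $\widetilde P$ and $\widetilde A$ by their stabilizers in $\Delta_N$. Both are compact, and $A$ has totally geodesic boundary. By Lemma \ref{lem:colors}(1), the quotient of $w_0^\perp$ by its stabilizer is a boundary component of both $P$ and $A$. Glue $P$ and $A$ along it. The result is a compact hyperbolic manifold $Y$ with right-angled corners and colored boundary, where the remaining boundary components of $A$ have color $w_0$. The set $\mathcal V(y)$ of colors at a point $y\in Y$ consists of pairwise orthogonal vectors.

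\subsection{The closed manifolds}
For $q\geq2$, let $W$ be the Coxeter group with a generator $s_w$ for each color $w$ on $\partial Y$, and with the following relations. The product $s_{v_i}s_{e_1}$ has order $2q$ for odd $i$, and $s_{v_i}s_{e_2}$ has order $2q$ for even $i$. The generators of every other orthogonal pair commute, and there are no further relations between generators.

Each set $\mathcal V(y)$ contains at most one $v_i$ with odd index and at most one with even index. So the subgroup $W_y$ that it generates is a product of at most two dihedral groups of order $4q$ and some groups of order two. Form the space
\[
U:=(W\times Y)/\sim,\qquad(g,y)\sim(g',y)\iff g^{-1}g'\in W_y,
\]
as in \cite[Chapter 5]{Davis}. Near each point, $U$ is a hyperbolic cone over the spherical join of at most two circles of length $2\pi q$ and a possibly empty round sphere. Such a join is a ${\rm CAT}(1)$ PL sphere. Thus $U$ is a piecewise hyperbolic PL manifold, and it is locally ${\rm CAT}(-1)$ \cite[II.3.14 and II.3.15]{BH}.

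Let $N_q$ be the quotient of $U$ by a torsion-free subgroup of finite index in $W$. It is a closed $(n+1)$-manifold. Its universal cover $X$ is ${\rm CAT}(-1)$, so $G=\pi_1(N_q)$ is hyperbolic and $\partial G=\partial X$. The ideal boundary of a simply connected, non-positively curved PL manifold of piecewise constant curvature is a sphere \cite[Theorem 3b.2]{DJ}. Hence $\partial X$ is homeomorphic to $\bS^n$.

\begin{lemma}\label{lem:building}
We have $\dimAR(\partial X)\geq1+\log(2q-1)/\operatorname{arccosh}2$.
\end{lemma}

\begin{proof}
Let $W_0$ be generated by $s_{v_1},\dots,s_{v_6},s_{e_1},s_{e_2}$. Let $Z:=(W_0\times\Pi)/\sim$, with the same identifications as above. This is a connected complex of right-angled hexagons, indexed by the cosets of $\langle s_{e_1},s_{e_2}\rangle$, and it maps naturally to $U$.

Consider the vertex of $\Pi$ on the sides $v_1,v_2$; the other vertices are alike. Its stabilizer in $W_0$ is $\langle s_{v_1},s_{e_1}\rangle\times\langle s_{v_2},s_{e_2}\rangle$. Each factor acts on one of the two circles of length $2\pi q$ in the link of $U$. In the first circle, the direction $-v_1$ is fixed by $s_{e_1}$, and its orbit consists of $2q$ points spaced $\pi$ apart. The same holds for $-v_2$ in the second circle. The link of $Z$ is the join of these two orbits. It is therefore the complete bipartite graph $K_{2q,2q}$, and its inclusion in the link of $U$ preserves distances truncated at $\pi$. So $Z\to U$ is a local isometry near the vertices. The same argument, with one circle, applies along the edges.

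By \cite[II.4.14]{BH}, the universal cover of $Z$ embeds isometrically in $X$. It is a simply connected complex of hexagons with links $K_{2q,2q}$, and hence is biLipschitz equivalent to the building $I_{6,2q}$ of \cite{Bourdon}. By \cite[Th\'eor\`eme 1.1]{Bourdon}, every metric quasisymmetric to a visual metric on $\partial I_{6,2q}$ has Hausdorff dimension at least $1+\log(2q-1)/\operatorname{arccosh}2$. The lemma follows by restricting metrics from $\partial X$.
\end{proof}

\subsection{A curve family of vanishing modulus}
Fix a point $o$ in the interior of $\widetilde A\subset\bH^{n+1}$, and identify $\partial\bH^{n+1}$ with the unit tangent sphere $\bS^n$ at $o$. The boundary hyperplanes of $\widetilde A$ cut off closed round balls $D_1,D_2,\ldots\subset\bS^n$. The limit set $\Sigma$ of $\widetilde A$ is the complement of their interiors. By Lemma \ref{lem:colors}(1), there is $c>0$ with
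\begin{equation}\label{eq:sep}
\dist(D_i,D_j)\geq c\min\{\diam D_i,\diam D_j\}\qquad(i\neq j).
\end{equation}
None of this depends on $q$.

\begin{lemma}\label{lem:holder}
There are $\tau>0$ and a $\tau$-H\"older function $f:\bS^n\to\R$ that is constant on each $D_i$, with $f=0$ on $D_1$ and $f=1$ on $D_2$.
\end{lemma}

\begin{proof}
Let
\[
\delta(x,y):=\min\Big\{|x-y|,\ \inf_i\big(\dist(x,D_i)+\dist(y,D_i)\big)\Big\}.
\]
This function is $1$-Lipschitz in each variable. Suppose that $\delta(x,y),\delta(y,z)<s$. If one of these inequalities is witnessed by the first term, or if both are witnessed by the same ball, then $\delta(x,z)\leq2s$. Otherwise they are witnessed by distinct balls at distance at most $2s$. By \eqref{eq:sep}, one of these balls has diameter at most $2s/c$. Then $|x-y|$ or $|y-z|$ is at most $(1+2/c)s$, and so $\delta(x,z)\leq(2+2/c)s$.

Lemma \ref{lem:frink} now gives a pseudometric $d'\asymp\delta^\tau$. It vanishes on each $D_i$. It is positive between $D_1$ and $D_2$, because the balls are disjoint and their diameters tend to zero. Take for $f$ a multiple of $d'(D_1,\cdot)$.
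\end{proof}

Since $A$ is locally convex in $U$, a lift of it is a convex subset of $X$ isometric to $\widetilde A$. We identify the two. Give $\partial X$ the visual metric $e^{-(\xi|\zeta)_o}$, which restricts to half the chordal metric on $\Sigma\subset\partial X$. Let $(G_k)$ be an approximation of $\partial X$. The spheres $\partial D_1$ and $\partial D_2$ are disjoint non-degenerate continua in $\Sigma$.

\begin{lemma}\label{lem:vanish}
If $p>n/\tau$, then $\Mod_p(\Gamma(\partial D_1,\partial D_2),G_k)\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Let $\Theta:\partial X\to\bS^n$ send a ray from $o$ to its initial direction. This map is continuous, and it is the identity on $\Sigma$. A ray that does not end in $\Sigma$ leaves $\widetilde A$ through a boundary hyperplane, so $\Theta$ sends it into some $D_i$. Consequently the continuous function $f\circ\Theta$ takes only countably many values on $\partial X\setminus\Sigma$.

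Let $\gamma\in\Gamma(\partial D_1,\partial D_2)$. Then $f\circ\Theta(\gamma)\supset[0,1]$, and so $f(\gamma\cap\Sigma)$ contains all but countably many points of $[0,1]$. Hence the function $\rho(v):=\osc_{v\cap\Sigma}f$, taken to be zero when $v$ misses $\Sigma$, is admissible. We have $\rho\lesssim L^{-\tau k}$. Since $\partial X$ is doubling and $\Sigma\subset\bS^n$, only $\lesssim L^{nk}$ sets of $G_k$ meet $\Sigma$. Therefore $\sum\rho(v)^p\lesssim L^{(n-\tau p)k}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
The exponent $\tau$ does not depend on $q$. So, by Lemma \ref{lem:building}, $Q:=\dimAR(\partial X)>n/\tau$ for all large $q$. If $\partial X$ had the CLP, then its exponent would be $Q$ by (F2), and (CLP1) would contradict Lemma \ref{lem:vanish}. Thus $\partial G$ does not have the CLP. By (F1) it is not quasisymmetric to a Loewner space, and by (F3) it does not attain its conformal dimension. Finally, the conformal dimension is a finite quasi-isometry invariant that tends to infinity with $q$, so infinitely many quasi-isometry classes occur.
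\end{proof}

\end{document}
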